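\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\FO}{\textnormal{\textsc{fo}}}
\newcommand{\MSO}{\textnormal{\textsc{mso}}}
\newcommand{\PSPACE}{\textnormal{\textsc{PSpace}}}
\newcommand{\G}{\mathcal G}
\newcommand{\val}{\mathsf{val}}
\newcommand{\name}[1]{\langle #1\rangle}

\title{The Groups Needed by a Regular List Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boja\'nczyk, Daviaud and Krishna proved that the first-order list functions are the \FO-transductions, and that adding prefix multiplication for all finite groups yields the \MSO-transductions. We determine which groups an individual function needs. From a regular list function one can compute a finite set of simple groups, such that the function can be programmed using a class of groups if and only if each of these simple groups divides a member of the class. In particular, it is decidable whether a regular string-to-string function is an \FO-transduction. We characterise this property by a pumping condition, and show that deciding it for two-way transducers is \PSPACE-complete.
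\end{abstract}

\section{Introduction}

The regular string-to-string functions can be defined by deterministic two-way transducers, by \MSO-transductions~\cite{EH}, or by streaming string transducers~\cite{AC}. Boja\'nczyk, Daviaud and Krishna~\cite{BDK} gave a small programming language for them. Its core, the first-order list functions, is built from operations such as reversing and flattening lists. Their main theorem says that this core defines exactly the \FO-transductions. To get all regular functions, they add prefix multiplication in finite groups.

This describes two extremes, where either no group or every group is available. It does not say which groups a given function needs, or whether it needs any. The goal of this paper is to answer these questions.

For languages, the groups can be read off the syntactic monoid. For functions, it is known that the \FO-transductions are those computed by \emph{some} aperiodic machine~\cite{FKT,CD}. However, a machine with groups can be equivalent to one without them, and no canonical machine is known on which aperiodicity could be tested, see the discussion in~\cite{BLSY}. The existing decidability results concern settings that do have a canonical object. Filiot, Gauwin and Lhote~\cite{FGL,FGL2} decide first-order definability for rational functions, using the bimachines of~\cite{RS}. Boja\'nczyk~\cite{Boj} decides it for regular functions under origin semantics, where the input position responsible for each output letter is prescribed. Colcombet, Dou\'eneau-Tabot and Lopez~\cite{CDL} decide it for polyregular functions with values in the integers. To our knowledge, the problem has remained open for regular functions under the usual semantics; see~\cite{MP} for background.

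Our first result, Theorem~\ref{thm:main}, extends the theorem of~\cite{BDK} to every class of finite groups, and makes it effective. The list functions over a class of groups are characterised in three ways: by logic, by a condition on the input-output behaviour, and by a finite set of simple groups that is computed from the function.

Our second result, Theorem~\ref{thm:fo}, concerns the case without groups. A regular function $f$ is first-order if and only if, for all words $x,u,y$, there are words $c_i,p_i$ and a number $N$ with
\[
 f(xu^{N+n}y)=c_0\,p_1^n\,c_1\cdots p_k^n\,c_k\qquad\text{for all } n\ge 0.
\]
For two-way transducers this can be decided in polynomial space, which is already the complexity of the problem for deterministic automata~\cite{CH}.

The proof does not construct a canonical machine. Instead, for each cut of the input separately, we divide the output into a part due to the prefix and a part due to the suffix, without introducing any periodicity that is absent from $f$. We then reconcile the divisions made at different cuts. Several ideas come from earlier work. The divisions are non-interactive versions of the protocols of~\cite{BLSY}. Treating the two sides in turn is reminiscent of~\cite{RS}, and finite test sets are used as in~\cite{CK}. The reconciliation rests on a variant of the bounded delay theorem of Filiot, Jecker, L\"oding and Winter~\cite{FJLW}, for which we include a short proof. Our pumping condition and the algebraic test behind our algorithm are string analogues of criteria from~\cite{CDL}.

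\paragraph*{Organisation of the paper.} Sections~\ref{sec:def} and~\ref{sec:ex} contain definitions and examples. Section~\ref{sec:main} states the results. In Section~\ref{sec:reg} we relate list functions to logic and show that the pumping condition is necessary. Sections~\ref{sec:prot} and~\ref{sec:orig} prove the converse, which is the heart of the paper. Section~\ref{sec:cx} deals with complexity, and Section~\ref{sec:concl} lists some open problems.

\section{Definitions}\label{sec:def}

Throughout, $\G$ is an arbitrary class of finite groups. All functions are total.

\subsection{List functions over a class of groups}

We recall the setting of~\cite{BDK}. Types are built from one-element sets using $+$, $\times$ and lists. The \emph{first-order list functions} are generated from constants, projections, co-projections, $\mathsf{distribute}$, $\mathsf{reverse}$, $\mathsf{flat}$, $\mathsf{append}$, $\mathsf{co\text{-}append}$ and $\mathsf{block}$, using disjoint union, composition, map and pairing. \emph{Prefix multiplication} in a finite group is the function
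\[
[g_1,\ldots,g_n]\mapsto[g_1,\ g_1g_2,\ \ldots,\ g_1\cdots g_n].
\]

\begin{definition}
The \emph{$\G$-list functions} are obtained by adding prefix multiplication for the groups in $\G$ to the generators above. When $\G$ contains all finite groups, they are called \emph{regular list functions}.
\end{definition}

By~\cite[Sections 5 and 7]{BDK}, the first-order list functions are the \FO-transductions, and the regular list functions are the \MSO-transductions. Moreover, values of any type can be encoded as bracketed strings, with first-order encoding and decoding. We identify a function between types with the string function that decodes its input, applies the function, and encodes the result. Thus we can work with functions $f:\Sigma^*\to\Gamma^*$ for finite alphabets $\Sigma,\Gamma$. Tuples of words are written with separators.

\subsection{Transductions over a class of groups}

A group \emph{divides} a monoid if it is a quotient of a subsemigroup which is a group. A finite monoid is a \emph{$\G$-monoid} if every simple group dividing it divides some member of $\G$. The $\emptyset$-monoids are the aperiodic ones.

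A \emph{predicate} is a property of a word together with a fixed number of positions in it. We view it as a language of words with marks. It is a \emph{$\G$-predicate} (a \emph{$\G$-language}, if there are no marks) if this language is recognised by a $\G$-monoid. The $\G$-monoids are closed under division, direct products and block products. This has the following standard consequence, see~\cite[Chapters V and VI]{Str}.

\begin{lemma}\label{lem:closure}
The $\G$-predicates contain the first-order predicates, and are closed under first-order definitions and relativisation to an interval. If positions are relabelled according to unary $\G$-predicates, then every $\G$-predicate of the relabelled word is a $\G$-predicate of the original word.
\end{lemma}

In a \emph{transduction with $c$ copies}, output positions are pairs consisting of an input position, called the \emph{origin}, and a number in $\{1,\ldots,c\}$. Predicates on the input say which pairs are present, what their letters are, and how they are ordered. The output on the empty word is given separately; this case distinction is harmless and we do not mention it again.

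\begin{definition}
A \emph{$\G$-transduction} is a transduction defined by $\G$-predicates.
\end{definition}

For $\G=\emptyset$ we get the \FO-transductions, and for all groups we get the \MSO-transductions, also called \emph{regular functions}. Regular functions are effectively the same as deterministic two-way transducers and are closed under composition~\cite{EH}. Their equivalence is decidable~\cite{Gur}.

\subsection{Power sequences}

\begin{definition}
A sequence of words $(z_n)$ is a \emph{power sequence} if there are a number $N$ and words $c_0,p_1,c_1,\ldots,p_k,c_k$ such that
\[
z_{N+n}=c_0\,p_1^n\,c_1\cdots p_k^n\,c_k\qquad\text{for all }n\ge0.
\]
The factors $p_i^n$ with $p_i$ nonempty are called \emph{blocks}. A word $u$ is \emph{aperiodic for $f$} if $n\mapsto f(xu^ny)$ is a power sequence for all words $x,y$.
\end{definition}

Power sequences are closed under termwise concatenation. Their lengths are eventually affine in $n$, and a power sequence of bounded length is eventually constant.

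\section{Examples}\label{sec:ex}

\begin{example}[A superfluous group]
A two-way transducer writes an $a$ for each even position, and then, in a second pass, an $a$ for each odd position. Its origins are not first-order definable, but the function is $w\mapsto a^{|w|}$, which is first-order. To remove a group, one may have to move origins by an unbounded amount.
\end{example}

\begin{example}[Halving]
For $a^n\mapsto a^{\lfloor n/2\rfloor}$, the preimage of every first-order language is first-order. However, the output length is not eventually affine, so $a$ is not aperiodic for this function. Thus the groups needed by a function cannot be read off the preimages of languages.
\end{example}

\begin{example}[A hidden phase]\label{ex:phase}
Map $a^n$ to the word $(abac)^n$ with the letter at position $2n+1$ replaced by $d$. This function is regular. Both the output length and the position of $d$ are affine in $n$. However, the letter after $d$ alternates between $b$ and $c$, so the outputs do not form a power sequence.
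\end{example}

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
Given a regular list function $f:\Sigma^*\to\Gamma^*$, one can compute a finite set $\mathcal S(f)$ of finite simple groups such that, for every class $\G$, the following are equivalent:
\begin{enumerate}
\item $f$ is a $\G$-list function;
\item $f$ is a $\G$-transduction;
\item there is a homomorphism $\eta$ from $\Sigma^*$ to a $\G$-monoid such that every word $u$ with $\eta(u)$ idempotent is aperiodic for $f$;
\item every group in $\mathcal S(f)$ divides a member of $\G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:fo}
A regular function $f$ is a first-order list function if and only if every word is aperiodic for $f$. Deciding this for a given deterministic two-way transducer is \PSPACE-complete.
\end{theorem}

Before the proofs, we record two immediate consequences of item~4.

\begin{corollary}
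\begin{enumerate}
\item If one can decide whether a given simple group divides a member of $\G$, then one can decide whether a given regular list function is a $\G$-list function.
\item If $f$ is both a $\G$-list function and a $\G'$-list function, then it can be programmed using only simple groups that divide both a member of $\G$ and a member of $\G'$.
\end{enumerate}
\end{corollary}

For instance, a function which can be programmed with counting modulo 2, and also with counting modulo 3, can be programmed with no counting.

The implications $1\Leftrightarrow2\Rightarrow3$ of Theorem~\ref{thm:main} are proved in Section~\ref{sec:reg}. The remaining ones use the following notion.

\begin{definition}
A function on $\Sigma^*$ is \emph{dominated by $f$} if every word that is aperiodic for $f$ is also aperiodic for it. A predicate is \emph{dominated by $f$} if, for every unmarked word $u$ that is aperiodic for $f$ and all marked words $x,y$, its truth value on $xu^ny$ is eventually constant.
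\end{definition}

\begin{theorem}\label{thm:key}
Given a regular function $f$, one can compute finitely many \MSO{} predicates, each dominated by $f$, and a transduction for $f$ whose predicates are first-order definable from them.
\end{theorem}

This theorem is proved in Sections~\ref{sec:prot} and~\ref{sec:orig}.

\begin{proof}[Proof of $3\Rightarrow4\Rightarrow2$ in Theorem~\ref{thm:main}]
Let $\mathcal S(f)$ consist of the simple groups that divide the syntactic monoid of some predicate from Theorem~\ref{thm:key}. Item 4 says that these predicates are $\G$-predicates, so it implies item 2 by Lemma~\ref{lem:closure}.

Assume item 3, and extend $\eta$ to marked words by ignoring marks. Let $\mu$ be the syntactic homomorphism of one of the predicates, and let $G$ be a group in its image. Some group $G'$ in the image of $(\mu,\eta)$ projects onto $G$. Consider an element $(\mu(u),\eta(u))$ of $G'$ with $\eta(u)$ idempotent. The sequence $\mu(u)^n$ is eventually constant: by domination if $u$ is unmarked, and because marks cannot repeat if $u$ is marked. So $\mu(u)$ is the identity of $G$. Hence the second projection is injective on $G'$, and $G$ divides a $\G$-monoid.
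\end{proof}

The first sentence of Theorem~\ref{thm:fo} follows too. If every word is aperiodic for $f$, then item 3 holds with $\G=\emptyset$ and the trivial monoid. The converse is a special case of Lemma~\ref{lem:fo-power} below.

\section{Registers}\label{sec:reg}

In this section we prove $1\Leftrightarrow2\Rightarrow3$, using the register updates of~\cite{BDK}. An \emph{update} assigns to each of $k$ registers a right-hand side, which is a word over letters and registers. We only use updates that are monotone and nonduplicating: when the right-hand sides are concatenated, the registers that occur do so in strictly increasing order. For a finite set of updates, let $\val$ be the function that applies a list of updates to empty registers and returns the first register. This is a first-order list function~\cite[Section 6]{BDK}.

The \emph{flow} of an update is the partial map which sends a register to the register whose right-hand side contains it. Flows preserve order, so their only cycles are fixed points. We call these the \emph{fixed} registers.

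A \emph{cut} of an input $w$ is a number $i\in\{0,\ldots,|w|\}$. Given a transduction, we write $O_i$ for the set of output positions with origin at most $i$.

\begin{lemma}\label{lem:normal}
For a $\G$-transduction $f$, each set $O_i$ is a union of boundedly many intervals. Moreover, $f=\val\circ r$, where $r$ relabels each position by an update, according to unary $\G$-predicates.
\end{lemma}

\begin{proof}
Consider two positions of $O_i$ whose successors are outside $O_i$. Suppose that they use the same copy, and that marking their origins in the prefix of length $i$ gives the same \MSO{} type, of sufficient rank. Then they have the same successor, and so they are equal. This bounds the number of maximal intervals.

After step $i$, let the $m$-th register store the $m$-th maximal interval of $O_i$. This interval is a concatenation of intervals of $O_{i-1}$ and boundedly many new letters. The resulting update is monotone and nonduplicating, and it is first-order definable from the predicates of $f$.
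\end{proof}

Note that there is a homomorphism $\eta$ into a $\G$-monoid such that the label given by $r$ depends only on the current letter and on the images under $\eta$ of the prefix before it and the suffix after it.

\begin{lemma}\label{lem:fo-power}
An \FO-transduction maps power sequences to power sequences. Consequently, along a power sequence, each first-order sentence is eventually constant, and the number of positions satisfying a first-order formula is eventually affine.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:normal} with $\eta$ aperiodic. In each block, all repetitions except boundedly many at the two ends receive the same labels, and for large $n$ the labels do not depend on $n$. So $r$ preserves power sequences.

For $\val$, it suffices to show that if the $k$ registers store power sequences, then they still do after applying $\beta^n$, where $\beta$ is a fixed update. A non-fixed register receives content only from non-fixed registers, along chains of length at most $k$. So from step $k$ on it stores a constant word. From then on, each step changes a fixed register by $X:=l\,X\,l'$ for constant words $l,l'$. This proves the first statement.

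For the second statement, output the truth value, or output one letter for each position satisfying the formula.
\end{proof}

\paragraph*{Proof of $2\Rightarrow3$.} Take $r$ and $\eta$ as above. If $\eta(u)$ is idempotent, then $r(xu^ny)$ has the form $\alpha\beta^{n-2}\gamma$ for $n\ge2$. Apply Lemma~\ref{lem:fo-power} to $\val$.\qed

\paragraph*{Proof of $2\Rightarrow1$.} It suffices to program $r$. For this, we annotate each position with the image of its prefix, reverse the word, annotate with the image of the suffix, and reverse again. Each annotation is done by a Mealy machine whose transition monoid is a $\G$-monoid. By the Krohn--Rhodes Theorem~\cite{KR}, such a machine is a composition of aperiodic machines, which are first-order, and machines that multiply in a simple group dividing the transition monoid. Such a simple group divides some $G\in\G$, and its products can be computed by lifting them to $G$.

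It remains to compute prefix products in $G$ on a list of pairs $(g,a)$ without losing the letters $a$. Fix $\gamma\ne1$ in $G$. Replace the $m$-th possible pair $(g,a)$, where $m\ge1$, by the list $1,g,1$ followed by $m$ repetitions of $\gamma,\gamma^{-1}$. This list has product $g$. After prefix multiplication, the encoded list can be recovered by dividing adjacent entries. Each code ends with a maximal stretch of at least two non-identity elements, whose length determines the pair. Both encoding and decoding are first-order.\qed

\medskip
The opposite implication needs one more lemma.

\begin{lemma}\label{lem:preimage}
The preimage of a $\G$-language under a $\G$-transduction is a $\G$-language.
\end{lemma}

\begin{proof}
Let the language be recognised by a $\G$-monoid $M$. Replace the words in the updates by their values in $M$. Such updates form a finite monoid $U$, where $gh$ means $g$ followed by $h$. By Lemmas~\ref{lem:closure} and~\ref{lem:normal}, it suffices to show that $U$ is a $\G$-monoid.

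Let $G$ be a group in $U$, with identity $e$. Flows form an aperiodic monoid, so all elements of $G$ have the same idempotent flow. Hence every $g\in G$ assigns constants to the non-fixed registers. Since $g=ge$, these constants do not depend on $g$. Substituting them in the right-hand side of a fixed register $X$ gives $l_X(g)\,X\,l'_X(g)$, where
\[
l_X(gh)=l_X(h)\,l_X(g)\qquad\text{and}\qquad l'_X(gh)=l'_X(g)\,l'_X(h).
\]
Since $g=eg$, these values determine $g$. So $G$ embeds in a direct product of copies of $M$ and its opposite monoid.
\end{proof}

\paragraph*{Proof of $1\Rightarrow2$.} We use induction on the list function. Prefix multiplication in a group from $\G$ is a $\G$-transduction, and the other generators are \FO-transductions. Pairing and disjoint union are immediate. For map, relativise the predicates to the items of the encoded list, which are first-order definable intervals. For composition, pull back the predicates of the second transduction along the first one, by applying Lemma~\ref{lem:preimage} to marked words.\qed

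\section{Protocols}\label{sec:prot}

We now begin the proof of Theorem~\ref{thm:key}. Fix a regular function $f$; from now on, ``dominated'' means dominated by $f$. The goal of this section is to divide the output between the two sides of a cut in a dominated way.

\subsection{Convolutions}

The \emph{convolution} of several words writes them on parallel tracks, aligned on the left and padded with blanks on the right. Convolution does not preserve power sequences in general, as shown by $(ab)^n$ and $a^nb^n$. It does so for words that are close to each other.

\begin{lemma}\label{lem:conv}
If $(z^1_n),\ldots,(z^m_n)$ are power sequences at pairwise edit distance bounded independently of $n$, then their convolution is a power sequence.
\end{lemma}

\begin{proof}
We use induction on the total number of blocks. If some sequence has no block, then all of them have bounded length, and are eventually constant.

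Otherwise, remove from all tracks constant prefixes of the same length, long enough to reach the first block of each track. After conjugating these blocks and shifting $n$, each $z^i_n$ begins with a block $p_i^n$, and the number of blocks is unchanged. Let $q_i$ be the primitive root of $p_i$. As the edit distance is bounded, $q_1^\omega$ and $q_i^\omega$ have arbitrarily long common factors. By the Fine--Wilf Theorem, all $q_i$ have the same length $d$.

Let $\gamma=\min_i|p_i|$, which is a multiple of $d$. Track $i$ begins with $(q_i^{\gamma/d})^n$. These prefixes have equal lengths, and their convolution is the $n$-th power of a fixed word. Removing them leaves power sequences with fewer blocks in total. Deleting prefixes of equal length at most doubles the edit distance, so the induction assumption applies.
\end{proof}

\subsection{A dominated protocol}

For $k$-tuples of words, write $X\star Y=X_1Y_1\cdots X_kY_k$.

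\begin{definition}
A \emph{protocol} for $f$ consists of a number $k$, two finite partitions $\mathcal L,\mathcal R$ of $\Sigma^*$ into regular languages, and, for all $L\in\mathcal L$ and $R\in\mathcal R$, regular functions $X^{L,R},Y^{L,R}:\Sigma^*\to(\Gamma^*)^k$, such that
\[
f(xy)=X^{L,R}(x)\star Y^{L,R}(y)\qquad\text{for all }x\in L,\ y\in R.
\]
\end{definition}

A two-way transducer gives a protocol. The classes are the behaviours of the transducer on prefixes and on suffixes. A pair of classes determines the states in which the run crosses the cut, and the tuples list the outputs of its successive stays on each side. This protocol may use groups that $f$ does not need.

\begin{lemma}\label{lem:protocol}
One can compute a protocol for $f$ in which all languages and all functions are dominated.
\end{lemma}

\begin{proof}
Starting with any protocol, we construct one in which $\mathcal L$ and the functions $X^{L,R}$ are dominated, the partition $\mathcal R$ is unchanged, and every function on suffixes is one of the old ones. Applying this construction, and then the same one with prefixes and suffixes exchanged, proves the lemma.

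Fix $R\in\mathcal R$. For $L,L'\in\mathcal L$, consider the system of word equations
\begin{equation}\label{eq:system}
X\star Y^{L,R}(y)=X'\star Y^{L',R}(y)\qquad(y\in R)
\end{equation}
in the $2k$ unknowns $X,X'$. Every system of word equations in finitely many unknowns is equivalent to a finite subsystem~\cite{AL}. So there is a finite nonempty $R_0\subseteq R$ such that, for all $L,L'$, the equations with $y\in R_0$ imply the others.

Let $W(x)$ be the convolution of the words $f(xy)$ for $y\in R_0$. If $x\in L'$, then each track is obtained by inserting $k$ constant words between the components of $X^{L',R}(x)$. So $W(x)$ can be computed from this tuple with a bounded buffer, and $W$ is a regular function. Also, the tracks are at bounded edit distance. Each track is dominated, as a function of $x$, by the definition of aperiodic words. By Lemma~\ref{lem:conv}, $W$ is dominated.

For $L\in\mathcal L$, let $C_{L,R}$ be the set of words $x$ for which some tuple $X$ satisfies
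\begin{equation}\label{eq:fit}
f(xy)=X\star Y^{L,R}(y)\qquad\text{for all }y\in R_0.
\end{equation}
Clearly $L\subseteq C_{L,R}$. Any solution of~\eqref{eq:fit} satisfies the equation for all $y\in R$. To see this, use~\eqref{eq:system} with $L'$ the class of $x$ and $X'=X^{L',R}(x)$.

A solution of~\eqref{eq:fit} is determined by the $k$ lengths $|X_1\cdots X_m|$. Given lengths yield a solution if and only if the constant words $Y^{L,R}_m(y)$ occur at the right places in each track, the stretches between them agree across tracks, and each track ends at the right place. All these comparisons are between positions at constant distances, so this is a first-order property of $W(x)$. Therefore $C_{L,R}$ is the preimage under $W$ of a first-order language. Likewise, the solution with lexicographically least lengths, call it $\tilde X^{L,R}(x)$, is obtained from $W(x)$ by an \FO-transduction. (If there is no solution, return empty words.) By Lemma~\ref{lem:fo-power}, both $C_{L,R}$ and $\tilde X^{L,R}$ are dominated, and they are regular.

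The new partition of prefixes consists of the atoms of the Boolean algebra generated by all the $C_{L,R}$. For an atom and a class $R$, choose $L$ such that $C_{L,R}$ contains the atom, and use the functions $\tilde X^{L,R}$ and $Y^{L,R}$.

To make this effective, let $R_0$ be the words of $R$ of length at most $m$, and increase $m$ until the construction yields a protocol. This can be checked by testing equivalence of regular functions on inputs $x\#y$.
\end{proof}

Fix such a protocol. Consider an input $w=xy$ with $x,y$ nonempty and $|x|=i$. Let $S_i$ be the set of positions of $f(w)$ that the protocol takes from the tuple $X^{L,R}(x)$. Let $S_0$ be empty, and let $S_{|w|}$ contain all positions. Each $S_i$ is a union of at most $k$ intervals. Unlike the sets $O_i$, the sets $S_i$ need not grow with $i$.

\begin{lemma}\label{lem:cuts}
Let $u$ be aperiodic for $f$. Fix words $x,y$, and finitely many cuts inside $x$ or inside $y$, ends included. Label each position of $f(xu^ny)$ by the set of those cuts whose set $S_i$ contains it. The labelled words form a power sequence.
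\end{lemma}

\begin{proof}
For one cut, the classes of the prefix and suffix are eventually constant, and the $2k$ components form power sequences, so the claim holds. The labelling can be replaced by marks at the boundedly many places where it changes; this translation is first-order in both directions. The marked words for different cuts differ in boundedly many positions. Conclude by Lemmas~\ref{lem:conv} and~\ref{lem:fo-power}.
\end{proof}

\section{Choosing new origins}\label{sec:orig}

In this section we turn the sets $S_i$ into a transduction, which completes the proof of Theorem~\ref{thm:key}. We treat periodic and non-periodic parts of the output separately.

\subsection{Anchors}

Let $\ell\ge1$, and pad a word $z$ with blanks on both sides. The \emph{window} of a position $j$ of $z$ is the factor $z[j-\ell..j+\ell]$. We call $j$ an \emph{$\ell$-anchor} if its window has no period of length at most $\ell$. The next lemma is our variant of the theorem from~\cite{FJLW}.

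\begin{lemma}\label{lem:delay}
Let $T_1,T_2$ be \MSO-transductions which have equal outputs on a regular language. One can compute $\ell$ and $K$ with the following property. For every input in this language, every $\ell$-anchor $j$ of the output and every cut $i$, the sizes of $O_i\cap[1,j]$ for $T_1$ and for $T_2$ differ by at most $K$.
\end{lemma}

\begin{proof}
Let both transductions use at most $c$ copies. Take a homomorphism into a finite monoid $M$ which recognises the language, and which has the following property. Replacing a factor by one with the same image preserves, in both transductions, the following information about output positions with origins outside that factor: presence, letters, order, successor, being first, and being last. Put $\ell=2c|M|$.

Call an input position \emph{protected} if it is the origin, under $T_1$ or $T_2$, of a position in the window of $j$. There are at most $4\ell+2$ protected positions. A \emph{move} replaces a factor of length $|M|$ without protected positions by a shorter word with the same image. Such a word always exists.

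After any sequence of moves the two outputs are still equal, and each transduction still produces the original window, including any blanks. Let $j_1$ and $j_2$ be the indices of its centre in the output, according to $T_1$ and $T_2$. Initially $j_1=j_2$. A move changes each index by at most $c|M|$. If it made them different, then the window would occur in one word at two places at distance at most $\ell$. It would thus have a period at most $\ell$, which is impossible. So $j_1=j_2$ throughout.

Write $j_1-j_2=\delta+\delta'$, where $\delta$ is the contribution of origins before the cut and $\delta'$ is the contribution of origins after it. We want to bound $\delta$. Apply moves before the cut for as long as possible. They do not change $\delta'$, and hence they do not change $\delta=-\delta'$. At the end, the prefix has length less than $(4\ell+3)|M|$. So we can take $K=c(4\ell+3)|M|$.
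\end{proof}

Fix an \MSO-transduction $T$ for $f$, with $c$ copies; from now on $O_i$ refers to $T$. Let $T'$ be the \MSO-transduction which inputs a word with a marked cut $0<i<|w|$ and runs the protocol. Its output positions with origin at most $i$ are exactly $S_i$. Apply Lemma~\ref{lem:delay} to $T'$ and to $T$, which ignores the mark, and call the resulting $\ell$-anchors simply \emph{anchors}. For every anchor $j$ and every cut $i$,
\begin{equation}\label{eq:delay}
\bigl|\,|S_i\cap[1,j]|-|O_i\cap[1,j]|\,\bigr|\le K.
\end{equation}
For the two extreme cuts this is trivial.

\paragraph*{Gaps.} Let $z=f(w)$. If a window has period $d\le\ell$, then the positions at distance $d$ from its centre are not blank, and so the window has no blanks at all. In particular, the first and last positions of $z$ are anchors. The windows of two adjacent non-anchors overlap in $2\ell$ letters, so by the Fine--Wilf Theorem they have the same least period.

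The \emph{gap} of an anchor $j$ consists of the positions strictly between $j$ and the next anchor. If the gap is nonempty, let $d\le\ell$ be the common least period of its windows, and let $q_j=z[j+1..j+d]$. This word is primitive, and the gap reads $q_j^{e_j}b_j$ with $|b_j|<d$. The positions where these $e_j$ occurrences of $q_j$ begin are the \emph{heads} of $j$. For an empty gap, $e_j=0$ and both $q_j$ and $b_j$ are empty. We have
\begin{equation}\label{eq:product}
z=\prod_{j\text{ anchor}} z[j]\;q_j^{e_j}\;b_j .
\end{equation}
Anchors and the words $q_j,b_j$ are first-order definable in $z$. So are the heads: by primitivity, they are the starting points of all occurrences of $q_j$ inside the gap.

Let $h_i(j)$ be the number of heads of $j$ that belong to $S_i$, and let $\Delta_i(j)=h_i(j)-h_{i-1}(j)$.

\begin{claim}\label{claim:bounded}
There is a computable bound $B$, independent of $w$, such that for every input position $i$:
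\begin{enumerate}
\item the symmetric difference of $S_i$ and $S_{i-1}$ contains at most $B$ anchors;
\item at most $B$ anchors $j$ satisfy $\Delta_i(j)\ne0$;
\item every anchor $j$ satisfies $|\Delta_i(j)|\le B$, and $h_{i'}(j)-h_i(j)\le B$ for all $i'<i$.
\end{enumerate}
\end{claim}

\begin{proof}
By~\eqref{eq:delay}, the number $|S_i\cap[1,j]|-|S_{i-1}\cap[1,j]|$ has absolute value at most $2K+c$ when $j$ is an anchor. The set $S_i\setminus S_{i-1}$ is a union of at most $2k$ intervals. Along each of them this number increases by one at each step, so the interval contains boundedly many anchors. The set $S_{i-1}\setminus S_i$ is treated symmetrically, which proves item 1.

If $\Delta_i(j)\ne0$, then the gap of $j$ meets the symmetric difference. So either $j$ belongs to the symmetric difference, or one of its boundedly many intervals begins in the gap. This proves item 2.

For item 3, suppose that the gap is nonempty, and let $j'$ be the next anchor. The heads run through the gap with step $d=|q_j|$, and $S_i$ consists of at most $k$ intervals. Using~\eqref{eq:delay} at $j$ and $j'$, we get
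\[
h_i(j)=\frac{|S_i\cap(j,j']|}{d}+O(1)=\frac{|O_i\cap(j,j']|}{d}+O(1).
\]
The last numerator is non-decreasing in $i$, with increments at most $c$.
\end{proof}

\subsection{The predicates}

For an input position $i$ and $m\le B$, let $\name{i,m}$ denote the $m$-th anchor in $S_i\setminus S_{i-1}$, if it exists. We call $(i,m)$ a \emph{name} of this anchor. Since $S_0$ is empty and $S_{|w|}$ is everything, each anchor has at least one name. The predicates in Theorem~\ref{thm:key} are the following. Their arguments are $i$ and $i'$, and their other parameters range over finite sets.
\begin{itemize}
\item[(P1)] The anchor $j=\name{i,m}$ exists, and $z[j]$, $q_j$, $b_j$ have given values.
\item[(P2)] The anchors $\name{i,m}$ and $\name{i',m'}$ exist, and $\name{i,m}\le\name{i',m'}$.
\item[(P3)] The anchor $j=\name{i,m}$ exists, and $\Delta_{i'}(j)$ has a given value in $[-B,B]$.
\end{itemize}

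\begin{claim}\label{claim:mso}
These predicates are effectively definable in \MSO.
\end{claim}

\begin{proof}
Output positions of $T$, and of $T'$ for a given cut $i$, are represented by input positions and copies, so \MSO{} can speak about both outputs. We first show that it can also match them at anchors.

Let $t$ be an output position of $T$ which is an anchor, and let $t'$ be an output position of $T'$ for cut $i$. For a cut $s$, let $\delta(s)$ be the number of positions up to $t$ whose $T$-origin is at most $s$, minus the number of positions up to $t'$ whose $T'$-origin is at most $s$. By Lemma~\ref{lem:delay}, $t$ and $t'$ have the same index in $z$ if and only if $\delta$ stays in $[-K,K]$ and ends at $0$. The increments of $\delta$ are definable, so a formula can guess and verify its values.

It follows that, for anchors of $T$, membership in $S_i$ is definable. This gives the names, and hence (P1) and (P2). For (P3), pass from the anchor to its match in $T'$, and count its heads with origin before the cut, modulo $2B+1$. This defines $h_{i'}(j)$ and $h_{i'-1}(j)$ modulo $2B+1$. By Claim~\ref{claim:bounded}, these residues determine $\Delta_{i'}(j)$.
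\end{proof}

\begin{claim}\label{claim:dom}
These predicates are dominated.
\end{claim}

\begin{proof}
Consider inputs $xu^ny$, where $u$ is aperiodic for $f$ and the positions $i,i'$ are marked in $x$ or $y$. Label the output for the cuts $i-1,i,i'-1,i'$. By Lemma~\ref{lem:cuts} this gives a power sequence. The predicates (P1) and (P2) are first-order sentences about the labelled output, so they are eventually constant by Lemma~\ref{lem:fo-power}. In (P3), the numbers $h_{i'}(j)$ and $h_{i'-1}(j)$ count positions satisfying first-order formulas, so they are eventually affine in $n$. Their difference is therefore eventually equal to the given value, or eventually different from it.
\end{proof}

\subsection{The transduction}

It remains to distribute the $e_j$ repetitions of $q_j$ among the input positions. The increments $\Delta_i(j)$ may be negative, so we use the increments of the running maximum:
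\[
\lambda_i(j)=\max_{i'\le i}h_{i'}(j)-\max_{i'<i}h_{i'}(j).
\]
These numbers are non-negative. They sum to $e_j$, because $h_0(j)=0$ and $h_i(j)\le e_j=h_{|w|}(j)$.

Let $d_i=\max_{i'\le i}h_{i'}(j)-h_i(j)$. By Claim~\ref{claim:bounded} we have $0\le d_i\le B$, and
\[
d_i=\max(0,\,d_{i-1}-\Delta_i(j)),\qquad
\lambda_i(j)=\max(0,\,\Delta_i(j)-d_{i-1}).
\]
So $d_i$ is the state of an automaton with states $\{0,\ldots,B\}$, which reads the increments and has transitions $d\mapsto\min(B,\max(0,d-\Delta))$. These maps preserve order, so the automaton is aperiodic. Hence $\lambda_i(j)$ is first-order definable from (P3), with a name of $j$ as a parameter. Furthermore, $\lambda_i(j)\le B$, and for each $i$ it is nonzero for at most $B$ anchors.

The new transduction writes, for each anchor $j$ in increasing order,
\[
z[j]\quad q_j^{\lambda_1(j)}\ \cdots\ q_j^{\lambda_{|w|}(j)}\quad b_j .
\]
By~\eqref{eq:product}, its output is $f(w)$. The piece $q_j^{\lambda_i(j)}$ has origin $i$. The pieces $z[j]$ and $b_j$ have as origin the least input position that occurs in a name of $j$.

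Each input position is thus the origin of boundedly many nonempty pieces, each of bounded length. A piece is identified by its origin, its kind, and the rank of its anchor among those that have such a piece at this origin. A name of this anchor is first-order definable from the predicates, since (P2) gives equality and order of named anchors. The letters of the piece are given by (P1) and $\lambda_i(j)$. Pieces are ordered first by their anchors, and then as displayed. So the transduction is first-order definable from (P1)--(P3). Together with Claims~\ref{claim:mso} and~\ref{claim:dom}, this proves Theorem~\ref{thm:key}, and therefore Theorem~\ref{thm:main}.

\section{Complexity}\label{sec:cx}

In this section we prove the second sentence of Theorem~\ref{thm:fo}. Deciding whether a deterministic automaton recognises a first-order language is \PSPACE-hard~\cite{CH}. Applying this to characteristic functions gives the lower bound. For the upper bound, we express the pumping condition by polynomial identities.

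\subsection{An algebraic test for power sequences}

Identify the output letters with distinct positive integers, and in this section number positions from $0$. Let $\rho$ be the homomorphism from words to matrices given by
\[
\rho(a)=\begin{pmatrix}\xi\zeta&a\zeta&0\\0&\zeta&a\\0&0&1\end{pmatrix},
\]
where $\xi,\zeta$ are indeterminates. Among the entries of $\rho(z)$ are $\zeta^{|z|}$ and
\[
A(z)=\sum_t z[t]\,\zeta^t,\qquad \Phi(z)=\sum_{s<t}z[s]\,z[t]\,\xi^s\zeta^t .
\]
The entry $\Phi$ is there to detect phases like the one in Example~\ref{ex:phase}.

A \emph{monomial} is $\xi^\alpha\zeta^\beta$ with $\alpha,\beta\in\mathbb Q$. We work in the field of rational functions in monomials. A sequence of scalars or matrices is \emph{flat} if, for large $n$, it equals a finite sum $\sum_\theta C_\theta\,\theta^n$ over monomials $\theta$. Sums, products and shifts of flat sequences are flat. We use two facts about flat sequences of scalars.
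\begin{itemize}
\item[(i)] Suppose that some $C_\theta$ is nonzero, and expand in increasing powers of $\zeta$. For large $n$, the lowest term is $c_n\zeta^{\beta n+\beta_0}$, where $(c_n)$ is flat, nonzero, and does not involve $\zeta$. Here $\beta$ is the least exponent of $\zeta$ in a monomial with $C_\theta\neq0$, and $\beta_0$ is the least order in $\zeta$ of the corresponding coefficients. Comparing orders in $\xi$ shows that $c_n\ne0$ for large $n$.
\item[(ii)] A flat sequence with finitely many values is eventually constant. Indeed, by (i) the coefficients $C_\theta$ are unique. So flat sequences, up to finitely many terms, form the group ring of $\mathbb Q^2$, which has no zero divisors.
\end{itemize}

\begin{lemma}\label{lem:flat}
A sequence of words $(z_n)$ is a power sequence if and only if $(\rho(z_n))$ is flat.
\end{lemma}

\begin{proof}
For nonempty $p$, the matrix $\rho(p)$ has three distinct monomials as eigenvalues. So $\rho(p)^n$ and $\rho(p)^{-n}$ are flat. This gives the left-to-right implication.

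Conversely, let $(\rho(z_n))$ be flat. By (i) applied to $\zeta^{|z_n|}$, the length $|z_n|$ is eventually affine. We use induction on its slope, which is a natural number. If the slope is $0$, then $A(z_n)$ is eventually constant by (ii), and so is $z_n$.

Suppose that the slope is positive. As $A(z_n)$ is a polynomial, (i) shows that no monomial in its expansion has a negative exponent of $\zeta$. Hence, for each $t$, the letter $z_n[t]$ is flat and thus eventually constant. Its limit is the coefficient of $\zeta^t$ in $C_1$, the constant part of the expansion. As $C_1$ is rational, these limits satisfy a linear recurrence, and they take finitely many values. So $z_n$ converges to an ultimately periodic word $c\,q^\omega$, with $q$ primitive. Multiplying by $\rho(c)^{-1}$, we may assume that $c$ is empty.

The series $A(q^\omega)$ and $\Phi(q^\omega)$ are rational functions. Let $m_n$ be the length of the longest common prefix of $z_n$ and $q^\omega$. The lowest term of $A(z_n)-A(q^\omega)$ is $\delta_n\zeta^{m_n}$, where $\delta_n$ takes finitely many nonzero values. By (i) and (ii), for large $n$ we have $m_n=\beta n+\beta_0$ with $\beta$ a positive integer, and $\delta_n$ is a constant $\delta$. The lowest term of $\Phi(z_n)-\Phi(q^\omega)$ is then
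\[
\delta\,\Bigl(\sum_{s<m_n}q^\omega[s]\,\xi^s\Bigr)\,\zeta^{m_n}.
\]
By (i), the sum in brackets is flat. Subtracting it from the full series and dividing by $\xi^{m_n}$, we see that $\sum_{s\ge0}q^\omega[m_n+s]\,\xi^s$ is flat. It takes finitely many values, so it is eventually constant. As $q$ is primitive, this means that $|q|$ divides $\beta$.

In particular $\beta\ge|q|$, so $z_n=q^{n-N}z'_n$ for some $N$ and all large $n$. The sequence $(\rho(z'_n))$ is flat, and $|z'_n|$ has a smaller slope. The induction assumption completes the proof.
\end{proof}

\subsection{The algorithm}

Let $f$ be given by a two-way transducer with states $Q$, which we may assume halts on the right endmarker. Below, ``polynomial'' and ``exponential'' refer to the size of the transducer.

A \emph{thread} of a word is the run which enters it on a given side in a given state, followed until it leaves. The \emph{type} of a word records, for each thread, where and in which state it leaves, if it does, and whether its output is empty. Types form a monoid of exponential size. For the outer words $x$ and $y$ below, the endmarkers are included.

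\paragraph*{Pumping an idempotent.} We recall a standard fact, see e.g.~\cite{BGMP}. If $v$ has idempotent type, then
\begin{equation}\label{eq:pump}
f(xv^{n+1}y)=c_0\,p_1^n\,c_1\cdots p_k^n\,c_k\qquad\text{for all }n\ge0,
\end{equation}
where $k\le2|Q|$, and each $p_j$ is a nonempty concatenation of outputs of threads of $v$, in a pattern determined by the types.

Indeed, a thread of $v^{n+1}$ that leaves on the side where it entered is a thread of $v$. A thread that crosses, say from left to right, first reaches the end of every copy of $v$ in the same state. It never crosses a copy backwards, since by idempotency it would then leave on the left. So it produces the same word between any two consecutive first arrivals.

\paragraph*{A recurrence.} Fix $x,u,y$, and put $z_n=f(xu^ny)$. Choose $D\geq1$, at most exponential, such that $v=u^D$ has idempotent type. With the words from~\eqref{eq:pump}, let $\alpha_j=|p_1\cdots p_j|$ and
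\[
\Theta=\{\xi^{\alpha_j/D}\zeta^{\alpha_{j'}/D}:0\le j\le j'\le k\}.
\]
Since the matrices are upper triangular, on the positive multiples of $D$ the sequence $\rho(z_n)$ is a linear combination of the sequences $\theta^n$ with $\theta\in\Theta$. Let $E$ be the shift operator, and define
\[
s_n=\Bigl(\prod_{\theta\in\Theta}(E-\theta)\Bigr)\rho(z_n).
\]
If $(\rho(z_n))$ is flat, then its monomials must lie in $\Theta$, so $s_n$ is eventually zero. Conversely, if $s_n$ is eventually zero, then $(\rho(z_n))$ is flat, because the roots of the recurrence are distinct monomials.

Apply~\eqref{eq:pump} with the prefixes $xu^e$ for $e<D$. It shows that, for $n\ge D$ in a fixed residue class modulo $D$, the sequence $s_n$ is a sum of polynomially many geometric sequences with nonzero ratios. Such a sum is either identically zero, in which case it vanishes eventually, or it has infinitely many nonzero terms, including one among the first polynomially many. By Lemma~\ref{lem:flat}, the following are therefore equivalent:
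\begin{itemize}
\item $(z_n)$ is not a power sequence;
\item $s_n\ne0$ for some $n\ge D$;
\item $s_n\ne0$ for some $n\ge D$ which is at most exponential.
\end{itemize}

\paragraph*{Short witnesses.} Substitute $\xi=\xi_0^D$ and $\zeta=\zeta_0^D$. The \emph{summary} of a word consists of its type and, for every thread with output $z$, the entries of $\rho(z)$ together with $\xi_0^{|z|}$ and $\zeta_0^{|z|}$. Threads that loop are ignored. A thread of a concatenation of two words consists of at most $4|Q|$ threads of these words. So, once the types are fixed, the summary of the concatenation is given by polynomials of degree at most $4|Q|$ in the two summaries.

Suppose that there is a witness $x,u,y,D,n$, with $D$ and $n$ at most exponential. Fix $D$, $n$ and the three types. A nonzero entry of $s_n$ is then given by a polynomial $F$ of exponential degree in the summaries of $x,u,y$. Keep $x,y$ fixed, and consider the function which maps $u$ to the value of $F$ if $u$ has the right type, and to $0$ otherwise.

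On a word $u'u''$, this function is a polynomial of exponential degree in the polynomially many entries of the summary of $u'$. Its coefficients depend only on $u''$ and the type of $u'$. Hence its Hankel matrix has at most exponential rank over $\mathbb Q(\xi_0,\zeta_0)$. A nonzero function of Hankel rank $r$ is nonzero on some word of length less than $r$, see~\cite[Chapter 2]{BR}. So we may take $u$ of exponential length. The same argument then shortens $x$ and $y$.

For these words, the entry of $s_n$ is a nonzero integer polynomial in $\xi_0,\zeta_0$, whose degree and coefficients are at most exponential. It is therefore nonzero at some point modulo some prime with polynomially many bits.

\paragraph*{Guessing a witness.} The algorithm guesses $D$, a number $n\ge D$, a prime, and values for $\xi_0,\zeta_0$, all with polynomially many bits. It guesses $x,u,y$ letter by letter, storing only their summaries modulo the prime. From these it computes the summaries of the required powers of $u$, checks that $u^D$ has idempotent type, and evaluates $s_n$. It accepts if the result is nonzero.

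The algorithm uses polynomial space, and it has an accepting run if and only if some word is not aperiodic for $f$. By Savitch's Theorem, the problem is in \PSPACE. This completes the proof of Theorem~\ref{thm:fo}.

\section{Conclusion}\label{sec:concl}

We have shown that a regular list function determines the simple groups needed to program it, and that these groups can be computed. Whether any group is needed can be decided in polynomial space for two-way transducers. We finish with three questions that are left open.

The first is the complexity for other classes of groups. Our algorithm for $\mathcal S(f)$ searches for test sets, and we have not bounded its running time. Is membership in \PSPACE{} for every fixed finite class $\G$?

The second is whether a pumping condition characterises the first-order polyregular functions. Decidability there would be at least as hard as an equivalence problem. Given first-order polyregular $f$ and $g$, map $w\#a^n$ to $f(w)$ for even $n$ and to $g(w)$ for odd $n$. This function is first-order exactly when $f=g$, and decidability of polyregular equivalence is open~\cite{BFS}.

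Finally, our argument depends on cutting the input at a single point, and on the combinatorics of periodic words. What should replace anchors when the outputs are trees?

\end{document}
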